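# Ribet's method for GLₙ without residual distinguishability

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dasgupta, Kakde, Silliman and Wang proved a Fitting-ideal form of Ribet's lemma for $\mathrm{GL}_2$ in which the two characters may be residually equal. We extend their theorem to $\mathrm{GL}_n$, with any number of constituents, arbitrary residual repetitions, and local conditions. For every division of the constituents into two sets, the product of the Fitting ideals of the extension modules between the two sets is integral over the congruence ideal. It lies in the ideal itself when neither set contains a repetition, or when the congruence ring is a quotient of a discrete valuation ring. An example for $\mathrm{GL}_3$ shows that the integral closure is needed in general.

## 1. Introduction

### 1.1. Previous results

Ribet's lemma [Ri] starts from an irreducible representation whose characteristic polynomials factor modulo an ideal $I$, and produces extensions between the factors. Since Mazur–Wiles [MW], one seeks a module of extensions whose Fitting ideal lies in $I$. The best results known to me are the following.

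* **Any $n$, no repeated residual constituent.** Bellaïche–Chenevier [BC, §1.5] treat arbitrary ideals in henselian local rings. The recent symplectic lemma of Sudarshan [Su] also assumes multiplicity one.
* **Any $n$, modulo the maximal ideal of a discrete valuation ring.** Bellaïche [Be] proved that the graph of nonsplit extensions between the distinct residual constituents is strongly connected.
* **$n=2$, repetition allowed.** Ophir–Weiss [OW] treat discrete valuation rings. Dasgupta–Kakde–Silliman–Wang [DKSW, Theorems 1.1 and 2.1] prove the Fitting-ideal bound over complete local rings, with local conditions.

Both [DKSW] and [Da] raise the problem of going beyond $\mathrm{GL}_2$. I know of no earlier bound modulo a general ideal for three or more constituents with repetitions.

### 1.2. New results

Write $P_X$ for the characteristic polynomial of a matrix $X$, and $\overline I$ for the integral closure of an ideal $I$. Write $\mathrm{Fitt}^0\subset\mathrm{Fitt}^1\subset\cdots$ for the Fitting ideals.

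Let $\Gamma$ be a topological group, $(T,\mathfrak m)$ a Noetherian local ring, and $K\supset T$ any commutative ring. We call $\rho:\Gamma\to \mathrm{GL}_n(K)$ *continuous* if it maps continuously into a finitely generated $T$-submodule of $M_n(K)$ with the $\mathfrak m$-adic topology. This is the property of continuous representations of compact groups used in [DKSW]. All characters and cocycles are continuous.

A cohomology class with values in matrices over a module $M$ is *surjective* if the entries of every representing cocycle generate $M$.

**Theorem A.** Let $I\subset\mathfrak m$ be an ideal and $B=T/I$. Let $\rho:\Gamma\to\mathrm{GL}_n(K)$ be continuous and absolutely irreducible over every residue field of $K$. Suppose that for all $g\in\Gamma$,
$$P_{\rho(g)}\in T[x],\qquad P_{\rho(g)}\equiv\prod_{i=1}^cP_{\rho_i(g)}\pmod I,$$
where the $\rho_i:\Gamma\to\mathrm{GL}_{n_i}(B)$ are continuous, with absolutely irreducible reductions $\bar\rho_i$. Put $h_{ij}=1$ if $\bar\rho_i\cong\bar\rho_j$, and $h_{ij}=0$ otherwise.

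Then there are finitely generated $B$-modules $M_{ij}$ and surjective classes
$$\kappa_{ij}\in H^1\big(\Gamma,\mathrm{Hom}(\rho_j,\rho_i)\otimes_BM_{ij}\big)$$
with the following property. For every partition $\{1,\dots,c\}=C\sqcup C'$ into nonempty sets, the ideal
$$\mathfrak F=\prod_{i\in C,\ j\in C'}\mathrm{Fitt}_T^{h_{ij}}(M_{ij})$$
satisfies:

(a) $\mathfrak F\subset\overline I$.

(b) $\mathfrak F\subset I$ if the $\bar\rho_i$ with $i\in C$ are pairwise nonisomorphic, and likewise for $C'$. This always holds when $c=2$.

(c) $\mathfrak F\subset I$ if at most one factor of $\mathfrak F$ has nonprincipal image in $B$.

The same inclusions follow with $\mathrm{Fitt}^0$ throughout. Part (a) also holds with $(T,I)$ replaced by any presentation $B=\Lambda/\mathfrak a$. In the usual Iwasawa-theoretic situation $\Lambda$ is a normal domain and $\mathfrak a$ is principal, so $\overline{\mathfrak a}=\mathfrak a$. In general $\overline I$ cannot be replaced by $I$, whichever modules and classes are chosen (§7).

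**Corollary B.** In Theorem A, suppose that $B=\mathcal O/\varpi^e$ for a discrete valuation ring $\mathcal O$ with uniformizer $\varpi$. Then for every partition,
$$\sum_{i\in C,\ j\in C'}\operatorname{length}_{\mathcal O}H^1\big(\Gamma,\mathrm{Hom}(\rho_j,\rho_i)\big)\ \ge\ e .$$

This is a quantitative analogue of Bellaïche's theorem: the extension graph, with edges counted by length, is $e$-edge-connected.

Our general result with local conditions is Theorem 5.1. The following special case has the same form as the main theorem of [DKSW].

**Theorem C.** Let $T\subset\tilde T\subset K$ be rings, $\tilde I\subset\tilde T$ an ideal, and $I=\tilde I\cap T$. Let $\rho:\Gamma\to\mathrm{GL}_n(K)$ be continuous, $n\ge2$, with
$$P_{\rho(g)}\in T[x],\qquad P_{\rho(g)}\equiv(x-\psi(g))\prod_{i=1}^{n-1}(x-\chi_i(g))\pmod I$$
for characters $\psi,\chi_i:\Gamma\to T^\times$. For each $v$ in a finite set $\Sigma\sqcup\Pi$, let a subgroup $\Gamma_v$ act on a rank one direct summand $W_v\subset K^n$ through $\xi_v:\Gamma_v\to\tilde T^\times$. Assume:

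* for $v\in\Sigma$, $\xi_v\equiv\psi\pmod{\tilde I}$ on $\Gamma_v$;
* for $v\in\Pi$, $\xi_v\equiv\chi_i\pmod{\tilde I}$ on a subgroup $\mathcal I_v\subset\Gamma_v$, for all $i$;
* for some $v_0\in\Sigma$, the line $W_{v_0}$ is not $\Gamma$-stable over any residue field of $K$.

Choose $g_v\in\Gamma_v$ for $v\in\Pi$. Then there are finitely generated $T$-modules $N_i$, cocycles $\kappa_i\in Z^1(\Gamma,N_i(\chi_i\psi^{-1}))$, and elements $y_{i,v}\in N_i$ for $v\in\Sigma$, such that:

* $y_{i,v_0}=0$, and $\kappa_i(g)=(\chi_i\psi^{-1}(g)-1)y_{i,v}$ for $v\in\Sigma$ and $g\in\Gamma_v$;
* $\kappa_i(\mathcal I_v)=0$ for $v\in\Pi$;
* $N_i$ is generated by $\kappa_i(\Gamma)$ and the $y_{i,v}$;
* the product
$$\prod_{i=1}^{n-1}\Big(\mathrm{Fitt}^0_T(N_i)\prod_{v\in\Pi}\big(\xi_v(g_v)-\chi_i(g_v)\big)\Big)$$
lies in the integral closure of $\tilde I$, and lies in $\tilde I$ if $n=2$.

The case $n=2$ contains [DKSW, Theorem 2.1]. (If their set $\Sigma$ is empty, add $v_0$ with $\Gamma_{v_0}=1$ and any line.) It also removes their assumption that $K$ is a product of local rings with principal maximal ideals, and it weakens their irreducibility assumption.

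### 1.3. Method

Everything follows from one determinant identity, Theorem 2.1, which holds over arbitrary commutative rings and needs no semisimplicity.

From [DKSW] I take the idea of passing to generic matrices and using rational cohomology to express a determinant through characteristic polynomials. I also take from there the comparison of two Koszul complexes, one for the relations and one for their upper right corners.

The new ingredients are a class on a Grassmannian that replaces their explicit determinant, an auxiliary frame that accounts for coboundaries, and the use of the vanishing in Lemma 3.2. The class globalizes a classical fact from linkage theory, due to Northcott and Wiebe: if two regular sequences are related by $s=\Theta b$, then $\det\Theta$ generates $((s):(b))/(s)$.

## 2. The determinant theorem

In §§2–5, $T\subset K$ are arbitrary commutative rings, $I\subset T$ is an ideal, and $B=T/I$. Let $n=p+q$ with $p,q\ge1$, and put $d=pq$. Let $A$ be a finitely generated associative $T$-algebra with $T$-algebra homomorphisms
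$$\rho:A\to M_n(K),\qquad\alpha:A\to M_p(B),\qquad\beta:A\to M_q(B).$$
Put $\sigma=\alpha\oplus\beta$. For each $v$ in a finite, possibly empty, set $S=\Sigma\sqcup\Pi$, fix a subset $L_v\subset A$ and a rank $q$ direct summand $W_v\subset K^n$. We assume the following.

**(H1)** For all $a$ in some multiplicative submonoid spanning $A$ over $T$, the polynomial $P_{\rho(a)}$ lies in $T[x]$ and reduces to $P_{\sigma(a)}$.

**(H2)** $\rho(L_v)W_v=0$ for all $v$. If $v\in\Sigma$, then $\beta(L_v)=0$. If $v\in\Pi$, then every matrix obtained by stacking finitely many $\sigma(x)$, $x\in L_v$, vertically has all its $(p+1)$-minors equal to zero.

**(H3)** For every homomorphism from $K$ to an algebraically closed field $\Omega$, there is no $A$-stable $q$-dimensional subspace of $\Omega^n$ that equals $W_v\otimes\Omega$ for all $v\in S$.

If $S=\emptyset$, then (H3) says that there is no stable $q$-dimensional subspace. Condition (H2) covers subspaces on which a local group acts by a character, in particular stable lines. We do not treat arbitrary stable subspaces of higher rank.

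Put $H=M_{p\times q}(B)$. A *marked derivation* with coefficients in a $B$-module $M$ consists of a $T$-linear map $\delta:A\to H\otimes M$ and elements $y_v\in H\otimes M$ such that
$$\delta(aa')=\alpha(a)\delta(a')+\delta(a)\beta(a'),\qquad \delta(x)+\alpha(x)y_v=0\quad(x\in L_v).$$

Choose generators $a=(a_1,\dots,a_r)$ of $A$, and put $m=r+|S|$. Write elements of $H^m$ as $(h,y)=((h_i),(y_v))$. For a noncommutative polynomial $f\in T\langle X_1,\dots,X_r\rangle$, let $\partial f(h)$ be the upper right block of $f$ evaluated at the matrices
$$\begin{pmatrix}\alpha(a_i)&h_i\\0&\beta(a_i)\end{pmatrix}.$$
The *basic relations* are the following maps $H^m\to H$:
$$\partial f(h)\quad\text{for }f(a)=0,\qquad\qquad\partial g(h)+\alpha(g(a))y_v\quad\text{for }g(a)\in L_v .$$

Setting $h_i=\delta(a_i)$ identifies marked derivations with the common zeros of the basic relations in $H^m\otimes M$. So marked derivations are represented by a finitely generated $B$-module $N(\alpha,\beta)$. Its generators are the $md$ entries of $(h,y)$, and its relations are spanned by the entries of the basic relations.

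Let $\mathcal E\subset\mathrm{End}_B(H)$ be the algebra spanned by the maps $h\mapsto\alpha(x)h\beta(x')$ with $x,x'\in A$. A *row* is a map
$$H^m\to H,\qquad (h,y)\mapsto\sum_ie_ih_i+\sum_ve_vy_v\qquad(e_i,e_v\in\mathcal E).$$
A *relation row* is a left $\mathcal E$-linear combination of basic relations.

**Theorem 2.1.** Assume (H1)–(H3). Let $\ell_1,\dots,\ell_{m-1}$ be relation rows. Let $\ell_m$ be any row not involving the $y_v$ with $v\in\Pi$. Then the endomorphism $\ell=(\ell_1,\dots,\ell_m)$ of $H^m\cong B^{md}$ has determinant $0$.

## 3. Tools

### 3.1. Koszul complexes and the Grassmannian

For a section $s$ of a vector bundle $E$, let $\mathrm{Kos}(s)$ be the Koszul complex, with $\bigwedge^kE^\vee$ in degree $-k$. It has a unit $\mathcal O\to\mathrm{Kos}(s)$ and a projection onto its lowest term,
$$\tau_s:\mathrm{Kos}(s)\otimes\det E\to\mathcal O[\operatorname{rank}E].$$
It is exact away from the zero scheme of $s$, and it resolves the structure sheaf of that scheme if $s$ is regular. A bundle map carrying $s$ to $s'$ induces a unit-preserving map $\mathrm{Kos}(s')\to\mathrm{Kos}(s)$.

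Let $G=\mathrm{GL}_n$, with standard representation $V$. Let $\mathrm{Gr}$ be the Grassmannian of rank $q$ subbundles of $V$, with tautological sequence $0\to\mathcal W\to V\to\mathcal Q\to0$. Its tangent bundle is $\mathcal H=\mathcal Hom(\mathcal W,\mathcal Q)$, and its canonical bundle is $\omega=(\det\mathcal H)^{-1}$. Over $\mathbb Z$ we have $R\Gamma(\mathrm{Gr},\mathcal O)=\mathbb Z$. Serre duality therefore gives a $G$-equivariant isomorphism
$$\mathrm{tr}:R\Gamma(\mathrm{Gr},\omega[d])\xrightarrow{\ \sim\ }\mathbb Z,$$
compatible with base change.

We write $\mathbb H_G^*(Z,-)$ for equivariant hypercohomology, that is, hypercohomology on the stack $[Z/G]$. For affine $Z$ this is the rational $G$-hypercohomology of the complex of global sections.

### 3.2. Cited results

Call a $G$-module over $\mathbb Z$ *good* if it is a direct sum of modules with finite filtrations by dual Weyl modules. Let $\mathbb S_\mu$ be the Schur functor of a partition $\mu$, normalized by $\mathbb S_{(k)}=\mathrm{Sym}^k$. We use four standard results, all valid over $\mathbb Z$.

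**(G1)** Good modules have no higher cohomology. Tensor products of good modules are good, and so are their restrictions to Levi subgroups. (Cline–Parshall–Scott–van der Kallen, Wang, Donkin, Mathieu; see [Ja, II.4 and Appendix B].)

In particular $\mathbb S_\mu V$ and $\mathbb S_\mu((V^\vee)^k)$ are good. For the second, restrict from $\mathrm{GL}_{nk}$ to $G^k$ and then to the diagonal.

**(G2)** For vector bundles $E,E'$, each $\mathrm{Sym}^j(E\otimes E')$ has a natural filtration with quotients $\mathbb S_\mu E\otimes\mathbb S_\mu E'$, $|\mu|=j$. The degree $j$ part of the ideal of $(p+1)$-minors is the step formed by the $\mu$ with more than $p$ parts. (See [ABW], [DEP].)

**(G3)** If $\mu$ has at most $p$ parts, then $\mathbb S_\mu V\to R\Gamma(\mathrm{Gr},\mathbb S_\mu\mathcal Q)$ is an isomorphism. Otherwise $\mathbb S_\mu\mathcal Q=0$. (Kempf vanishing; see [Ja, II.4.5 and II.8.8].)

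**(G4)** The ring $\mathbb Z[\mathrm{End}(V)^r]^G$ is generated by the coefficients of the characteristic polynomials of words in the $r$ generic matrices. (Donkin [Do]; see also [DP].)

If $C$ is good and $T$ is any ring, the universal coefficient theorem gives $H^0(G_T,C\otimes T)=C^G\otimes T$ and $H^{>0}(G_T,C\otimes T)=0$. The module $\mathbb Z[\mathrm{End}(V)^r]$ is good by (G1) and (G2), so (G4) also holds over $T$.

### 3.3. Three lemmas

**Lemma 3.1.** Assume (H1). Let $x_1,\dots,x_k\in A$ and $\Psi\in T[\mathrm{End}(V)^k]^G$. Then $\Psi(\rho(x_1),\dots,\rho(x_k))$ lies in $T$ and reduces to $\Psi(\sigma(x_1),\dots,\sigma(x_k))$.

*Proof.* Write the $x_i$ as $T$-linear combinations of elements of the monoid in (H1). Substituting these combinations into $\Psi$ gives another invariant polynomial. Apply (G4) and (H1) to it. ∎

**Lemma 3.2.** Let $E$ be a finite direct sum of copies of $\mathrm{End}(V)^\vee$, and let $C$ be good. Then
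$$H^i\big(G_T,\textstyle\bigwedge^kE\otimes C\otimes T\big)=0\qquad\text{for }i\ge\max(k,1).$$

*Proof.* We use induction on $k$, for all $C$ at once. The case $k=0$ was noted above. For $k\ge1$ there is an exact sequence of free $\mathbb Z$-modules
$$0\to\textstyle\bigwedge^kE\to\bigwedge^{k-1}E\otimes\mathrm{Sym}^1E\to\cdots\to\mathrm{Sym}^kE\to0 .$$
It remains exact after tensoring with $C\otimes T$. So it suffices to show that
$$H^{i-j}\big(G_T,\textstyle\bigwedge^{k-1-j}E\otimes\mathrm{Sym}^{j+1}E\otimes C\otimes T\big)=0\qquad(0\le j<k).$$
The module $\mathrm{Sym}^{j+1}E\otimes C$ is good by (G1) and (G2). Also $i-j\ge k-j\ge\max(k-1-j,1)$. Hence the induction hypothesis applies. ∎

The next lemma is Kempf's description of determinantal varieties.

**Lemma 3.3.** Let $U$ be a finite free $\mathbb Z$-module. Let $D\subset\mathrm{Hom}(V,U)$ be defined by the $(p+1)$-minors of the universal map $x$.

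(a) For the section $x|_{\mathcal W}$ on $\mathrm{Hom}(V,U)\times\mathrm{Gr}$, the unit induces an isomorphism $\mathcal O_D\cong R\mathrm{pr}_{1*}\mathrm{Kos}(x|_{\mathcal W})$. The ring $\mathcal O(D)$ is $\mathbb Z$-free.

(b) If $U=V^k$, then $\mathcal O(D)$ and the ideal of $D$ are good.

(c) Let $x_v:B^n\to B^{k_v}$, $v\in\Pi$, be linear maps. On $\mathrm{Gr}_B^\Pi$, with tautological subbundles $\mathcal W_v$, let $s$ be the section $(x_v|_{\mathcal W_v})_v$, possibly with additional zero components in trivial bundles. Then the unit
$$B\to\mathbb H^0(\mathrm{Gr}_B^\Pi,\mathrm{Kos}(s))$$
is surjective, and its kernel is generated by the $(p+1)$-minors of the $x_v$.

*Proof.* The section $x|_{\mathcal W}$ is regular. Its zero scheme is the vector bundle over $\mathrm{Gr}$ with sheaf of functions $\mathrm{Sym}(\mathcal Q\otimes U^\vee)$. By (G2) and (G3), this sheaf has no higher cohomology. Its global sections are the quotient of $\mathrm{Sym}(V\otimes U^\vee)$ by the filtration step with more than $p$ parts. This proves (a). Part (b) follows from (G1) and (G2).

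For (c), suppose first that there are no additional components. By (a), the Künneth formula and derived base change,
$$R\Gamma(\mathrm{Kos}(s))=\Big(\bigotimes_v\mathcal O(D_v)\Big)\otimes^{\mathbf L}_{\mathbb Z[x]}B,$$
where $\mathbb Z[x]$ is the polynomial ring on the entries of all the $x_v$. This complex has the asserted $H^0$ and no cohomology in positive degrees. Additional zero components add direct summands $\mathrm{Kos}(s)[j]$ with $j>0$, and these do not affect $\mathbb H^0$. ∎

## 4. Proof of Theorem 2.1

We construct an invariant polynomial $\Psi$ with $\Psi(\rho(a))=0$ and $\Psi(\sigma(a))=\pm\det\ell$. The theorem then follows from Lemma 3.1.

### Step 0. Normalizing the generators

Only finitely many basic relations occur in $\ell_1,\dots,\ell_{m-1}$. For each one of the form $\partial g(h)+\alpha(x)y_v$, with $x=g(a)$, adjoin $x$ as a new generator, with variable $X'$ and coordinate $h'$. Add the relation row $\partial(X'-g)=h'-\partial g(h)$, and replace the basic relation by $h'+\alpha(x)y_v$. Row operations show that the determinant changes at most by a sign.

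We may therefore assume that the basic relations that occur are
$$\partial f_j(h)\quad(1\le j\le t),\qquad h_i+\alpha(a_i)y_v\quad(v\in S,\ i\in R_v).$$
Here the $R_v\subset\{1,\dots,r\}$ are disjoint, and $a_i\in L_v$ for $i\in R_v$.

### Step 1. The equations

Work over $T$, and choose lifts $\tilde\beta_i\in M_q(T)$ of the $\beta(a_i)$. Consider the $G$-schemes
$$\mathcal X=\mathrm{End}(V)^r,\qquad Z=\mathcal X\times V^q\times\mathrm{Gr}^S,\qquad\tilde Z=Z\times\mathrm{Gr}.$$
Let $X_i$ be the universal endomorphisms, $u$ the universal $n\times q$ matrix, and $\mathcal W_v$ the tautological bundles on $\mathrm{Gr}^S$. The symbols $\mathcal W,\mathcal Q,\mathcal H,\omega$ refer to the last factor of $\tilde Z$.

The following table defines an equivariant bundle $E$ on $Z$, an invariant section $\phi$ of $E$, and a natural quotient $\bar E$ of $E$ on $\tilde Z$. Let $s$ be the image of $\phi$ in $\bar E$. The last column is verified in Step 5.

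| Type | Component of $\phi$ | Summand of $E$ | Summand of $\bar E$ | Linearization of $s$ |
|---|---|---|---|---|
| 1 | $f_j(X)$, $1\le j\le t$ | $\mathrm{End}(V)$ | $\mathcal H$ | $\partial f_j(h)$ |
| 2 | $X_i$ restricted to $\mathcal W_v$, $i\in R_v$ | $\mathcal Hom(\mathcal W_v,V)$ | $\mathcal Hom(\mathcal W_v,\mathcal Q)$ | $h_i+\alpha(a_i)y_v$ |
| 3 | $X_iu-u\tilde\beta_i$, $1\le i\le r$ | $V^q$ | $\mathcal Q^q$ | $h_i$ |
| 4 | $-u\bmod\mathcal W_v$, $v\in\Sigma$ | $(V/\mathcal W_v)^q$ | $(V/\mathcal W_v)^q$ | $y_v$ |

On $\tilde Z$ put
$$\mathcal N=\mathcal H^r\oplus\bigoplus_{v\in S}\mathcal Hom(\mathcal W_v,\mathcal Q),$$
a bundle of rank $md$. Let $b$ be the section of $\mathcal N$ induced by the $X_i$ and the inclusions $\mathcal W_v\subset V$. Let $\bar u$ be the image of $u$ in $\mathcal Q^q$.

Let $Y$ be the zero scheme of $(b,\bar u)$. It is the locus where $\mathcal W$ is stable under every $X_i$, equals every $\mathcal W_v$, and contains the columns of $u$. Thus $s|_Y=0$.

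Let $\mathcal U\subset\tilde Z$ be the affine chart where $\mathcal W$ and $\mathcal W_v$ are the column spans of $\binom z1$ and $\binom{w_v}1$. Change basis by $\left(\begin{smallmatrix}1&-z\\0&1\end{smallmatrix}\right)$. The components of $(b,\bar u)$ become the upper right blocks of the transformed $X_i$, the matrices $w_v-z$, and the upper block of the transformed $u$. They are part of a coordinate system on $\mathcal U$. The translates of $\mathcal U$ by permutation matrices cover $Y$, so $(b,\bar u)$ is regular.

### Step 2. The class

On $Y$, the summands of $\bar E$ of types 1 and 2 equal $\mathcal H$, and those of types 3 and 4 equal $\mathcal Q^q$. The $X_i$ act on both $\mathcal W$ and $\mathcal Q$.

Write each $\ell_k$ as an $\mathcal E$-linear combination of entries of the last column of the table. Use types 1 and 2 for $k<m$, and types 3 and 4 for $k=m$. The coefficients are sums of operators $h\mapsto\alpha(g(a))\,h\,\beta(g'(a))$, with $g,g'$ noncommutative polynomials. Replace each such operator by
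$$h\mapsto g(X)|_{\mathcal Q}\;h\;g'(X)|_{\mathcal W}\quad(k<m),\qquad\quad h\mapsto g(X)|_{\mathcal Q}\;h\;g'(\tilde\beta)\quad(k=m).$$
This defines an equivariant map
$$\lambda:\bar E|_Y\to(\mathcal H^{m-1}\oplus\mathcal Q^q)|_Y .$$
Its target has rank $md$. Since $\mathcal N|_Y=\mathcal H^m|_Y$, the determinant of the target is the restriction of
$$\mathcal L=\det\mathcal N\otimes\det(\mathcal Q^q)\otimes\omega .$$
So $\bigwedge^{md}\lambda$ is an invariant section of $(\bigwedge^{md}\bar E^\vee\otimes\mathcal L)|_Y$.

By regularity of $(b,\bar u)$, the map
$$\mathrm{Kos}(b)\otimes\mathrm{Kos}(\bar u)\otimes\mathrm{Kos}(s)\otimes\mathcal L\longrightarrow(\mathrm{Kos}(s)\otimes\mathcal L)|_Y\tag{4.1}$$
is a quasi-isomorphism. Its target has zero differential. Hence $\bigwedge^{md}\lambda$ defines a class
$$\eta\in\mathbb H_G^{-md}\big(\tilde Z,\ \mathrm{Kos}(b)\otimes\mathrm{Kos}(\bar u)\otimes\mathrm{Kos}(s)\otimes\mathcal L\big).$$
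Put $\mathcal C=\mathrm{Kos}(\bar u)\otimes\det(\mathcal Q^q)\otimes\omega$. Applying $\tau_b$ to $\eta$ gives
$$\eta'\in\mathbb H^0_G\big(\tilde Z,\mathcal C\otimes\mathrm{Kos}(s)\big).$$
Now apply $\mathrm{Kos}(s)\to\mathrm{Kos}(\phi)$, then $\tau_{\bar u}:\mathcal C\to\omega[d]$, and then $\mathrm{tr}$ along the last factor. We obtain
$$\zeta\in\mathbb H^0_G(Z,\mathrm{Kos}(\phi)).$$

### Step 3. The class is an invariant polynomial

We show that the unit map
$$\mathcal O(\mathcal X)^G\to\mathbb H_G^0(Z,\mathrm{Kos}(\phi))\tag{4.2}$$
is surjective.

The centre $\mathbb G_m\subset G$ acts trivially on $\mathcal X\times\mathrm{Gr}^S$ and on the summands of $E$ of types 1 and 2. It acts with weight $-1$ on the coordinates of $u$ and on the duals of the summands of types 3 and 4. Parts of nonzero central weight have no equivariant cohomology. So we may discard the factor $V^q$ and the equations of types 3 and 4.

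Push forward along $\mathrm{Gr}^S$. The sets $R_v$ are disjoint, so Lemma 3.3(a) and the Künneth formula turn the Koszul complex of the type 2 equations into $\mathcal O_D$. Here $D\subset\mathcal X$ is defined by the $(p+1)$-minors of the stacked matrices $(X_i)_{i\in R_v}$, for $v\in S$. The target of (4.2) is therefore the degree zero $G$-hypercohomology of a bounded complex with
$$\textstyle\bigwedge^k(\mathrm{End}(V)^t)^\vee\otimes\mathcal O(D)\quad\text{in degree }-k.$$

By Lemma 3.3(b) and (G1), both $\mathcal O(D)$ and the ideal of $D$ are base changes of good modules. In the hypercohomology spectral sequence, the terms of total degree zero are
$$H^k\big(G,\textstyle\bigwedge^k(\mathrm{End}(V)^t)^\vee\otimes\mathcal O(D)\big).$$
They vanish for $k\ge1$ by Lemma 3.2. Hence $\mathcal O(D)^G$ surjects onto the target of (4.2). The ideal of $D$ has no $H^1$, so $\mathcal O(\mathcal X)^G$ surjects onto $\mathcal O(D)^G$.

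Thus $\zeta=\Psi\cdot1$ for some $\Psi\in T[\mathrm{End}(V)^r]^G$.

### Step 4. The value at $\rho$

Consider the $K$-point of $Z$ given by $X_i=\rho(a_i)$, $u=0$ and $\mathcal W_v=W_v$. The section $\phi$ vanishes there. So the pullback of $\mathrm{Kos}(\phi)$ has $H^0=K$, and $\zeta$ pulls back to $\Psi(\rho(a))$.

By (H3), $b$ vanishes nowhere on the fibre $\mathrm{Gr}_K$ over this point. Hence $\mathrm{Kos}(b)$ is locally contractible on the fibre, and $\eta$ pulls back to zero. The operations leading from $\eta$ to $\zeta$ commute with base change. Therefore $\Psi(\rho(a))=0$. By Lemma 3.1,
$$\Psi(\sigma(a))=0\quad\text{in }B.\tag{4.3}$$

### Step 5. A local formula for $\eta'$

Put $u_0=\binom01$, and let $o\in\mathrm{Gr}$ be its column span. Let $z_0\in(Y\cap\mathcal U)(B)$ be the point
$$X_i=\sigma(a_i),\qquad u=u_0,\qquad\mathcal W=\mathcal W_v=o.$$

On $\mathcal U$ use the standard trivializations of all bundles. Since $s|_Y=0$, we can write $s=\Theta(b,\bar u)$ for a bundle map $\Theta:\mathcal N\oplus\mathcal Q^q\to\bar E$ on $\mathcal U$. Extend $\lambda$ to $\mathcal U$, and let $\theta_1,\dots,\theta_{md}\in\bar E^\vee$ be its components.

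Each $\theta_k-\theta_k\circ\Theta$ is a cycle of degree $-1$ in the Koszul algebra of $(b,\bar u,s)$. The product of these cycles maps to $\bigwedge^{md}\lambda$ under (4.1), so it represents $\eta|_{\mathcal U}$. The map $\tau_b$ extracts its component in $\bigwedge^{md}\mathcal N^\vee$. Hence
$$\eta'|_{\mathcal U}=\pm\det(\lambda\circ\Theta|_{\mathcal N})\cdot1 .$$

To compute this at $z_0$, keep $u=u_0$ and $\mathcal W=o$, and consider the point over $B[\varepsilon]/(\varepsilon^2)$ with
$$X_i=\begin{pmatrix}\alpha(a_i)&\varepsilon h_i\\0&\beta(a_i)\end{pmatrix},\qquad\mathcal W_v=\text{column span of }\binom{\varepsilon y_v}{1}.$$
At this point $b=\varepsilon(h,y)$ and $\bar u=0$. Block multiplication shows that $s$ is $\varepsilon$ times the last column of the table. So that column is $\Theta|_{\mathcal N}$ at $z_0$. By the definition of $\lambda$, we get $\lambda\circ\Theta|_{\mathcal N}=\ell$ at $z_0$. Therefore
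$$\eta'(z_0)=\pm\det\ell\in B.\tag{4.4}$$

### Step 6. The value at $\sigma$

Map $Z_\sigma=\mathrm{Gr}_B^\Pi$ to $Z$ by setting $X_i=\sigma(a_i)$, $u=u_0$, and $\mathcal W_v=o$ for $v\in\Sigma$. (If $\Pi=\emptyset$, then $Z_\sigma=\operatorname{Spec}B$.)

For $u=u_0$, the section $\bar u$ and the complex $\mathcal C$ are defined on $\mathrm{Gr}_{\mathbb Z}$. There $\bar u$ is regular with zero scheme $\{o\}$. We have two maps $R\Gamma(\mathrm{Gr},\mathcal C)\to\mathbb Z$.

* The first restricts to $o$ and projects to the degree zero term. It is an isomorphism because $\mathrm{Kos}(\bar u)$ resolves $\mathcal O_o$.
* The second is $\mathrm{tr}\circ\tau_{\bar u}$. By self-duality of the Koszul complex, it is Serre dual to the unit $R\Gamma(\mathcal O)\to R\Gamma(\mathrm{Kos}(\bar u))=R\Gamma(\mathcal O_o)$. So it is also an isomorphism.

The two maps therefore agree up to sign.

Let $\eta_o\in\mathbb H^0(Z_\sigma\times\{o\},\mathrm{Kos}(s))$ be obtained by restricting $\eta'$ and projecting $\mathcal C|_o$ to its degree zero term. The complex $\mathrm{Kos}(\phi)$ is pulled back from $Z_\sigma$. So the comparison above and the Künneth formula show that $\zeta|_{Z_\sigma}$ is, up to sign, the image of $\eta_o$ under $\mathrm{Kos}(s)\to\mathrm{Kos}(\phi)$.

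On $Z_\sigma\times\{o\}$, all components of $\phi$ and $s$ are zero sections of trivial bundles, except those of type 2 with $v\in\Pi$. This uses $\beta(L_v)=0$ for $v\in\Sigma$. The remaining components of $\phi$ are the restrictions to $\mathcal W_v$ of the constant maps $\sigma(a_i)$. Those of $s$ are the restrictions of the constant maps $(\alpha(a_i)\ \ 0)$. Thus Lemma 3.3(c) applies to both sections.

Applied to $s$, the lemma gives $\eta_o=\gamma\cdot1$ for some $\gamma\in B$. Restricting to $z_0$, where $s=0$, gives $\gamma=\pm\det\ell$ by (4.4). Hence
$$\Psi(\sigma(a))\cdot1=\zeta|_{Z_\sigma}=\pm\det\ell\cdot1\quad\text{in }\mathbb H^0(Z_\sigma,\mathrm{Kos}(\phi)).$$
Applied to $\phi$, the lemma and (H2) show that $B\to\mathbb H^0(Z_\sigma,\mathrm{Kos}(\phi))$ is injective. So $\det\ell=\pm\Psi(\sigma(a))$, which is zero by (4.3). ∎

## 5. Fitting ideals

Keep (H1)–(H3). Suppose that $\alpha=\bigoplus_i\alpha_i$ and $\beta=\bigoplus_j\beta_j$, where each $\alpha_i:A\to M_{p_i}(B)$ and each $\beta_j:A\to M_{q_j}(B)$ is surjective. Put $N_{ij}=N(\alpha_i,\beta_j)$. Define ideals $\mathfrak F_{ij}\subset B$ in one of two ways, the same way for all $i,j$.

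(i) If $\Pi=\emptyset$, put $\mathfrak F_{ij}=\mathrm{Fitt}_B^{p_iq_j}(N_{ij})$.

(ii) For a fixed $v_0\in\Sigma$, put $\mathfrak F_{ij}=\mathrm{Fitt}^0_B\big(N_{ij}/\langle\text{entries of }y_{v_0}\rangle\big)$.

**Theorem 5.1.**

(a) For every surjection of commutative rings $\Lambda\to B$ with kernel $\mathfrak a$, the product of the preimages of the $\mathfrak F_{ij}$ lies in $\overline{\mathfrak a}$.

(b) If $A\to\prod_iM_{p_i}(B)$ and $A\to\prod_jM_{q_j}(B)$ are each surjective, then $\prod\mathfrak F_{ij}=0$.

(c) If $B$ is local and at most one $\mathfrak F_{ij}$ is nonprincipal, then $\prod\mathfrak F_{ij}=0$.

*Proof.* Write $\nu=(i,j)$. The algebra $\mathcal E$ preserves the block decomposition $H=\bigoplus H_\nu$, where $H_\nu$ has rank $d_\nu=p_iq_j$. It surjects onto each $\mathrm{End}_B(H_\nu)$.

Call $\ell=(\ell_1,\dots,\ell_m)$ *admissible* if $\ell_1,\dots,\ell_{m-1}$ are relation rows, and $\ell_m$ is any row in case (i), or lies in $\mathcal Ey_{v_0}$ in case (ii). The admissible tuples form a left $\mathcal E$-module. Let $\Delta_\nu(\ell)$ be the determinant of $\ell$ on $H_\nu^m$. Theorem 2.1 gives
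$$\prod_\nu\Delta_\nu(\ell)=0 .\tag{5.1}$$

The ideal $\mathfrak F_\nu$ is generated by determinants of $md_\nu$ linear forms on $H_\nu^m$, of which the first $(m-1)d_\nu$ are relations of $N_\nu$. The last $d_\nu$ forms are arbitrary in case (i), and involve only $y_{v_0}$ in case (ii). Since $\mathcal E\to\mathrm{End}_B(H_\nu)$ is onto, every such list of forms comes from an admissible tuple. So the elements $\Delta_\nu(\ell)$ generate $\mathfrak F_\nu$.

Choose an admissible tuple $\ell^\nu$ for each $\nu$.

Under the hypothesis of (b), $\mathcal E$ contains the projectors $e_\nu$ onto the $H_\nu$. Apply (5.1) to $\sum e_\nu\ell^\nu$. This gives $\prod\Delta_\nu(\ell^\nu)=0$, which proves (b).

In general, adjoin commuting variables $t_\nu$ to $T$, $K$ and $A$. This preserves (H1)–(H3). Put
$$F_\nu=\Delta_\nu\Big(\sum_\mu t_\mu\ell^\mu\Big)\in B[t].$$
Then $\prod F_\nu=0$ by (5.1). By multilinearity all coefficients of $F_\nu$ lie in $\mathfrak F_\nu$. The coefficient of $t_\nu^{md_\nu}$ is $\Delta_\nu(\ell^\nu)$.

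For (a) we use Kronecker's theorem: given finitely many polynomials, a product of one coefficient from each is integral over the ideal generated by the coefficients of their product. (This is Gauss's lemma over valuation rings together with the valuative criterion [HS, 1.1.5 and 6.8.3].) Any lifts of the $F_\nu$ to $\Lambda[t]$ have product in $\mathfrak a[t]$. So any product of lifts of the $\Delta_\nu(\ell^\nu)$ lies in $\overline{\mathfrak a}$. As the choices vary, these products generate the ideal in (a).

For (c), let $\mathfrak F_\nu$ be principal for $\nu\ne\nu_0$. Since $B$ is local, we can choose $\ell^\nu$ so that $\Delta_\nu(\ell^\nu)$ generates $\mathfrak F_\nu$ for these $\nu$. Then $F_\nu=\Delta_\nu(\ell^\nu)F'_\nu$, where $F'_\nu$ has a coefficient equal to $1$. By McCoy's theorem such a polynomial is not a zero divisor. Hence
$$F_{\nu_0}\prod_{\nu\neq\nu_0}\Delta_\nu(\ell^\nu)=0.$$
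Since $\ell^{\nu_0}$ is arbitrary, (c) follows. ∎

## 6. Proofs of the main results

**Proof of Theorem A.** Let $A$ be the image of $T[\Gamma]$ in $M_n(K)\times\prod_iM_{n_i}(B)$. It is a finite $T$-module, and $\Gamma\to A$ is continuous by the Artin–Rees lemma. By the density theorem and Nakayama's lemma, $A$ surjects onto $\prod_{i\in J}M_{n_i}(B)$ whenever the $\bar\rho_i$, $i\in J$, are pairwise nonisomorphic.

For any partition, (H1)–(H3) hold with $S=\emptyset$, $\alpha=\bigoplus_C\rho_i$ and $\beta=\bigoplus_{C'}\rho_j$. So Theorem 5.1, in case (i), applies to the modules $N_{ij}=N(\rho_i,\rho_j)$. These do not depend on the partition.

Fix $i,j$. Write $N=N_{ij}$, $H=\mathrm{Hom}(\rho_j,\rho_i)$, $d=n_in_j$, $h=h_{ij}$ and $k=T/\mathfrak m$. An element $z\in H\otimes M$ defines the inner derivation $x\mapsto\rho_i(x)z-z\rho_j(x)$. By universality, this construction corresponds to a map $\iota:N\to H^\vee$. By Schur's lemma, $\iota\otimes k$ has rank $d-h$.

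Choose $z_1,\dots,z_{d-h}\in N$ mapping to a basis of the image of $\iota\otimes k$, and put $M_{ij}=N/\langle z_1,\dots,z_{d-h}\rangle$. The $\iota(z_l)$ are part of a basis of $H^\vee$, so the $z_l$ span a free direct summand of $N$. Thus
$$N\cong M_{ij}\oplus B^{d-h},\qquad\mathrm{Fitt}_B^h(M_{ij})=\mathrm{Fitt}_B^d(N).$$
Fitting ideals commute with base change. So Theorem 5.1 gives (a)–(c), as well as the version of (a) over $\Lambda$.

Let $\delta$ be the universal derivation pushed forward to $M_{ij}$, and put $\kappa_{ij}(g)=\delta(g)\rho_j(g)^{-1}$. This is a cocycle. It is continuous because $\delta$ is $T$-linear on $A$.

Suppose that the entries of a cohomologous cocycle generate a proper submodule. Then there is a nonzero map $f:M_{ij}\to k$ such that $f\circ\delta$ is inner. Viewed on $N$, the map $f$ then factors through $\iota\otimes k$. It kills the $z_l$, so it is zero, a contradiction. Hence $\kappa_{ij}$ is surjective. ∎

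These extensions are $A$-modules. They therefore satisfy every linear relation common to $\rho$ and the $\rho_i$. For instance, they are unramified wherever $\rho$ and the $\rho_i$ are.

**Proof of Corollary B.** Write $\mathrm{Fitt}^{n_in_j}_{\mathcal O}(N_{ij})=(\varpi^{s_{ij}})$. Theorem 5.1(c) gives $\sum s_{ij}\ge e$.

The module of derivations with coefficients in $B$ is $\mathrm{Hom}_B(N_{ij},B)$, which is isomorphic to $N_{ij}$. Its quotient by the inner derivations embeds in $H^1(\Gamma,\mathrm{Hom}(\rho_j,\rho_i))$. The inner derivations are generated by $n_in_j$ elements. So $\mathrm{Fitt}^0_{\mathcal O}$ of the quotient is contained in $(\varpi^{s_{ij}})$, and the quotient has length at least $s_{ij}$. ∎

**Proof of Theorem C.** Let $A$ be the image of $T[\Gamma]$ in $M_n(K)\times(T/I)^n$ under $\rho$, the $\chi_i$ and $\psi$. Let $N_i$ be the universal $T/I$-module carrying a $(\chi_i,\psi)$-derivation $\delta$ of $A$ and elements $y_v$, $v\in\Sigma$, subject to
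$$y_{v_0}=0,\qquad\delta(g)+(\chi_i(g)-\psi(g))y_v=0\quad(v\in\Sigma,\ g\in\Gamma_v),\qquad\delta(\mathcal I_v)=0\quad(v\in\Pi).$$
Put $\kappa_i=\psi^{-1}\delta$ and $y_{i,v}=-y_v$. As above, $N_i$ is finitely generated and $\kappa_i$ is continuous. The first three conclusions hold by construction.

We apply §5 to $\tilde T\subset K$, $\tilde B=\tilde T/\tilde I$ and the algebra $A\otimes_T\tilde T$, with $\alpha=\bigoplus\chi_i$ and $\beta=\psi$. Let $L_v$ consist of the elements $g-\xi_v(g)$, where $g\in\Gamma_v$ if $v\in\Sigma$, and $g\in\mathcal I_v\cup\{g_v\}$ if $v\in\Pi$. Only the condition on minors in (H2) needs proof.

Fix $v\in\Pi$, and put $x_v=g_v-\xi_v(g_v)$ and $z=\prod_i\chi_i(x_v)\in\tilde B$. Every other element of $L_v$ is killed by $\alpha$. So the only $n$-minors that can be nonzero are $\pm z\psi(x)$ with $x\in L_v$. On the span of $L_v$ we have $\det\rho=0$, hence $\det\sigma=0$ by Lemma 3.1. Applying this to $x_v$, and to $x_v+x$ for $x\ne x_v$, gives $z\psi(x)=0$ for all $x\in L_v$. Thus (H2) holds.

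The module $N(\chi_i,\psi)/\langle y_{v_0}\rangle$ is obtained from $N_i\otimes_T\tilde B$ by adding, for each $v\in\Pi$, one generator $y_v$ and one relation
$$\delta(g_v)=(\xi_v(g_v)-\chi_i(g_v))\,y_v .$$
Its relation matrix is block triangular. So its zeroth Fitting ideal contains the image of
$$\mathrm{Fitt}^0_T(N_i)\prod_{v\in\Pi}(\xi_v(g_v)-\chi_i(g_v)).$$
Now use Theorem 5.1 in case (ii): part (a) for general $n$, and part (b) for $n=2$. ∎

## 7. The integral closure is necessary

**Proposition 7.1.** There is an instance of Theorem A with $T$ a complete regular local ring, $\Gamma$ profinite, $n=3$, and characters $\rho_i=\chi_i$ satisfying $\bar\chi_1\ne\bar\chi_2=\bar\chi_3$, with the following property. For any $B$-modules $M_2,M_3$ carrying surjective classes in $H^1(\Gamma,M_j(\chi_j\chi_1^{-1}))$,
$$\mathrm{Fitt}^0_T(M_2)\,\mathrm{Fitt}^0_T(M_3)\not\subset I .$$

*Proof.* Take
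$$T=\mathbb F_5[[a_1,a_2,b_1,b_2,t]],\qquad K=\operatorname{Frac}T,\qquad I=(t,\ a_1b_1,\ a_2b_2,\ a_1b_2+a_2b_1).$$
Then $a_1b_2\notin I$. Let $E_{kl}$ denote the matrix units. Let $A\subset M_3(T)\times B^3$ be the $T$-algebra generated by
$$e=(E_{11};1,0,0),\qquad x_i=\big((a_i+b_i)E_{33};\,0,a_i,b_i\big)\quad(i=1,2),$$
$$w=(tE_{21};0,0,0),\qquad w'=(tE_{32};0,0,0),\qquad w''=(tE_{13};0,0,0).$$
Let $\rho,\chi_1,\chi_2,\chi_3$ be the four projections, and put $\Gamma=A^\times$. All the generators other than $e$ lie in the Jacobson radical, and $1+e$ is a unit. So $\Gamma$ spans $A$. Since $E_{21},E_{32},E_{13}$ generate $M_3(K)$, the representation $\rho$ is absolutely irreducible.

*The congruence.* By Lemma 3.1 it suffices to compare characteristic polynomials on words in the generators. The only case that is not immediate is a nonconstant monomial $\mu$ in $x_1,x_2$. There we need
$$\mu(a+b)=\mu(a)+\mu(b),\qquad\mu(a)\mu(b)=0\quad\text{in }B.$$
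These follow from the generators of $I$, which also force every monomial of degree at least $3$ involving both an $a$ and a $b$ to vanish.

*The cocycles.* Let $j\in\{2,3\}$, and let $\kappa$ represent a surjective class with values in $M_j$. The element $s=1+e$ acts on $M_j(\chi_j\chi_1^{-1})$ by $2^{-1}=3$. After subtracting a coboundary we may assume that $\kappa(s)=0$.

Put $e'=1-e$ and $\Gamma_0=(eAe)^\times\times(e'Ae')^\times$. Every $g\in\Gamma_0$ commutes with $s$, so $3\kappa(g)=\kappa(g)$ and $\kappa(g)=0$. It follows that $\kappa$ is equivariant for conjugation by $\Gamma_0$.

The map $z\mapsto\kappa(1+z)$ is additive on $eAe'$ and on $e'Ae$. Conjugation by $s$ multiplies $eAe'$ by $2$, while $s$ acts on the coefficients by $3$. So this map vanishes on $eAe'$. For $z\in e'Ae$, equivariance gives
$$\kappa(1+xz)=\chi_j(x)\,\kappa(1+z)\tag{7.1}$$
for every unit $x$ of $e'Ae'$. This ring is local, so by additivity (7.1) holds for all $x\in e'Ae'$.

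We have $x_ie=w'e=w''e=0$, and hence $e'Ae=(e'Ae')w$. Also $\Gamma=(1+e'Ae)\,\Gamma_0\,(1+eAe')$. So $M_j$ is generated by $\kappa(1+w)$. Since $x_iw=0$, equation (7.1) shows that $\chi_j(x_i)$ kills this cyclic module. Therefore $a_1\in\mathrm{Fitt}^0_T(M_2)$ and $b_2\in\mathrm{Fitt}^0_T(M_3)$, while $a_1b_2\notin I$. ∎
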